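\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Af}{\mathbf A_f}
\newcommand{\As}{\mathbb A}
\newcommand{\U}{\mathbf U}
\newcommand{\G}{\mathbf G}
\newcommand{\C}{\mathbf C}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\HH}{\mathcal H}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Kin}{K_{\mathrm{in}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
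\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}

\title{Endoscopy on definite special unitary eigenvarieties at critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33 (11F70, 11F80, 11F85)}

\begin{document}

\begin{abstract}
We determine which members of an endoscopic $L$-packet for a definite special unitary group occur among the overconvergent forms attached to a given refinement. The result holds in every rank and for every critical type, at generic crystalline points satisfying the Taylor--Wiles hypotheses. A member occurs exactly when its character of the group of self-twists is a product of simple roots in the support of the critical type. When the critical type is a product of distinct simple transpositions we also compute, under an irreducibility hypothesis, the local Hecke algebra and the multiplicity of each member in the eigenspace.
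\end{abstract}
\maketitle

\section{Introduction}

Fix an odd prime $p$. Labesse and Langlands discovered that only some members of a global $L$-packet for $\SL_2$ are automorphic \cite{LL}. Their constraint can fail for $p$-adic automorphic forms. Ludwig found non-classical overconvergent eigenforms for $\SL_2$ with classical eigenvalues, and asked what role the non-automorphic members of a packet play in the $p$-adic theory \cite{L1,L2}. Johansson and Ludwig answered this for $\SL_2$ over a totally real field: those members appear at critical refinements \cite{JL}. They expected their method to extend to other groups, but to our knowledge no such criterion has been proved in higher rank.

In this article we answer the question for definite special unitary groups of any rank. The answer depends only on the set of simple transpositions occurring in the \emph{critical type} of the refinement. It interpolates between the classical multiplicity formula, which persists at non-critical refinements, and the absence of any constraint.

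The argument for $\SL_2$ rests on the smoothness of the eigenvariety for $\GL_2$. In higher rank the corresponding eigenvariety is singular for most critical types \cite[Theorem 1.2]{BHS3}. Our main theorem includes these singular points.

\subsection{Critical types and self-twists}\label{subsec:setup}
Let $F/F^+$ be a CM extension which is unramified at every finite place and split at the $p$-adic places, with $\zeta_p\notin F$. Let $\U$ be a unitary group for $F/F^+$ in $n\geq 2$ variables, compact at infinity and quasi-split at the finite places. Write $\det:\U\to\C$ for the determinant, where $\C$ is the norm one torus. Its kernel is the special unitary group $\G$.

We fix a hyperspecial subgroup of $\U$ at each inert place and call their product $\Kin$. At each split place $v$ we choose $\tilde v\mid v$ in $F$ and identify $\U(F_v^+)$ with $\GL_n(F_v^+)$. Let $\Af$ be the finite adeles of $F^+$. Let $\As$ be the restricted product of the $F_v^+$ over the split places $v\nmid p$, so that $\U(\As)=\GL_n(\As)$ and $\G(\As)=\SL_n(\As)$.

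Let $\pi$ be an automorphic representation of $\U$ which is unramified above $p$ and has a non-zero $\Kin$-fixed vector. Let $\rho:G_F\to\GL_n(L)$ be its Galois representation, where $L/\Q_p$ is finite and large. We make two assumptions throughout.
\begin{enumerate}
\item[(H1)] The group $\bar\rho(G_{F(\zeta_p)})$ is absolutely irreducible and adequate \cite[Definition 2.3]{Thorne}.
\item[(H2)] For $v\mid p$, the eigenvalues $\phi_{v,i}$ of the linearized crystalline Frobenius of $\rho|_{G_{F_{\tilde v}}}$ satisfy $\phi_{v,i}/\phi_{v,j}\notin\{1,q_v\}$ for $i\neq j$. Here $q_v$ is the order of the residue field.
\end{enumerate}
A \emph{refinement} is an ordering of the $\phi_{v,i}$ for each $v\mid p$. We fix one, and write $x$ for the resulting point of the eigenvariety of $\U$.

An embedding $\sigma:F^+\to L$ determines a place $v\mid p$ and an $n$-dimensional $L$-vector space $D_\sigma$, the $\sigma$-component of $D_{\mathrm{dR}}(\rho|_{G_{F_{\tilde v}}})$. This space is the sum of $n$ Frobenius eigenlines. We write $P_{\sigma,i}$ for the sum of the first $i$ of them. The Hodge filtration on $D_\sigma$ has distinct jumps $h_{\sigma,1}<\dots<h_{\sigma,n}$. As in \cite{Bergdall}, the \emph{critical type} of $x$ is the collection of permutations $w=(w_\sigma)_\sigma$ for which the induced filtration on $P_{\sigma,i}/P_{\sigma,i-1}$ jumps at $h_{\sigma,w_\sigma(i)}$. The refinement is non-critical if $w=1$.

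A finite order character $\chi$ of $\C(F^+)\backslash\C(\Af)$ gives a Hecke character $z\mapsto\chi(z/\bar z)$ of $F$, and so a character $\chi_F$ of $G_F$. The group of \emph{self-twists} of $x$ is
\[
A=\{\chi \;:\; \rho\otimes\chi_F\simeq\rho\text{ and }\chi\text{ is trivial at the $p$-adic places}\}.
\]
It is the part of the centralizer of the projective parameter of $\pi$ which fixes the refinement, and it is an elementary abelian $2$-group (Lemma \ref{lem:two}). For $\chi\in A$ there is a matrix $J_\chi$, unique up to a scalar, with $J_\chi\rho J_\chi^{-1}=\rho\otimes\chi_F$. It commutes with the decomposition groups above $p$, so it acts on the $i$th Frobenius eigenline of $D_\sigma$ by a scalar $\epsilon_{\sigma,i}(\chi)$. The ratios
\[
\alpha_{\sigma,i,j}(\chi)=\epsilon_{\sigma,i}(\chi)/\epsilon_{\sigma,j}(\chi)
\]
are characters of $A$. They are the roots of $\PGL_n$, restricted to $A$.

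\begin{definition}
The \emph{critical subgroup} $Q_x\subset\widehat A$ is generated by the characters $\alpha_{\sigma,i,i+1}$ for which the transposition $(i\;\,i+1)$ occurs in a reduced word for $w_\sigma$.
\end{definition}

\subsection{Main results}
Let $S_x$ be the generalized eigenspace for $x$ in the overconvergent automorphic forms on $\U$ of the weight of $x$, invariant under $\Kin$ and of any level in $\GL_n(\As)$ (see Section \ref{subsec:forms}). Its subspace $S_x^{\cl}$ of classical forms is isomorphic to the component $\pi_\As$ of $\pi$. Let $S_x^{\G}$ be the space of restrictions to $\G(\Af)$ of the functions in $S_x$. It is the direct summand of the finite slope forms on $\G$ that belongs to the twist class of $x$ (Remark \ref{rem:summand}).

The restriction of $\pi_\As$ to $\SL_n(\As)$ is a multiplicity-free direct sum of irreducible representations \cite{Tadic}. These form the packet $\Pi$. The group $A$ acts on $S_x^{\cl}$ by multiplication by $\chi\circ\det$. This action commutes with $\SL_n(\As)$, so $A$ acts on each $\tau\in\Pi$ by a character $\eta_\tau$. Conjugating $\tau$ by $g\in\GL_n(\As)$ multiplies $\eta_\tau(\chi)$ by $\chi(\det g)$, so every character of $A$ arises. The restrictions of the classical forms make up the members with $\eta_\tau=1$. This is the classical multiplicity formula in our setting.

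Let $S$ be a non-empty finite set of split places prime to $p$, outside of which $\pi_\As$ is unramified. Write $E_S\subset S_x^{\G}$ for the space of \emph{eigenforms}. These are the vectors which are fixed by $\SL_n(\mathcal O_v)$ at the places $v\notin S$ of $\As$, and are eigenvectors for the spherical Hecke algebras of $\G$ at those places and for the $U_p$-operators of $\G$. The group $\prod_{v\in S}\SL_n(F_v^+)$ acts on $E_S$.

\begin{theorem}\label{thm:main}
Let $\tau\in\Pi$ be spherical outside $S$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\tau$ is a subquotient of $S_x^{\G}$.
\item[(b)] $\tau_S$ is a subquotient of $E_S$.
\item[(c)] $\eta_\tau\in Q_x$.
\end{enumerate}
\end{theorem}

If $\alpha_{\sigma,i,i+1}(\chi)=1$ for one $\sigma$ and all $i$, then $J_\chi$ is scalar and $\chi=1$. So we obtain the following consequences.

\begin{corollary}
If $x$ is non-critical, only the members with $\eta_\tau=1$ occur in $S_x^{\G}$. If $Q_x\neq1$, there are non-classical eigenforms on $\G$ with the eigenvalues of $x$. If a single $w_\sigma$ preserves none of the sets $\{1,\dots,i\}$ with $1\le i<n$, then every member of $\Pi$ occurs.
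\end{corollary}

At smooth points we can also count. Let
\[
I=\{(\sigma,i,j)\;:\; i<j\text{ and }w_\sigma(i)>w_\sigma(j)\}
\]
be the set of inversions of $w$. Let $E/F$ be the extension cut out by the $\chi_F$ with $\chi\in A$. Let $R$ be the completed local Hecke algebra of $\U$ at $x$, and let $R_\G\subset R$ be generated by the weights and the Hecke operators of $\G$.

\begin{theorem}\label{thm:mult}
Suppose that each $w_\sigma$ is a product of distinct simple transpositions. Suppose also that each irreducible constituent of $\rho|_{G_E}$ is absolutely irreducible on every open subgroup.
\begin{enumerate}
\item[(a)] We have $R_\G=R^A$. Here $R$ is a power series ring in $n[F^+:\Q]$ variables. The group $A$ acts on one variable by $\alpha_a$ for each $a\in I$, and fixes the other variables.
\item[(b)] If $\tau\in\Pi$ is spherical outside $S$, the multiplicity of $\tau_S$ in $E_S$ is the number of subsets $I'\subset I$ such that the family $(\alpha_a)_{a\in I'}$ is linearly independent over $\mathbf F_2$ and has product $\eta_\tau$.
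\end{enumerate}
\end{theorem}

When $n=2$ and $|A|=2$, a member with $\eta_\tau\neq1$ has multiplicity equal to the number of critical embeddings. This matches the count following \cite[Theorem 5]{JL}. Example \ref{ex:cm} realizes every critical type when $n$ is a power of two. Remark \ref{rem:cubic} shows that the second hypothesis of Theorem \ref{thm:mult} cannot be dropped.

Two related results concern $\U$ itself. Bella\"iche found singular endoscopic points with reducible Galois representation \cite{Bellaiche}. Hellmann, Hernandez and Schraen found non-classical eigenforms for $n=3$ whose origin is local at $p$ rather than endoscopic \cite{HHS}. A conjectural description of overconvergent eigenspaces in general is given in \cite[Section 9.6]{EGH}.

\subsection{Sketch of proof}
As in \cite{JL}, we recover forms on $\G$ from forms on $\U$ by taking invariants under twisting. Thus we must find the constituents of $S_x$ under the joint action of $\GL_n(\As)$ and $A$. Let $A_0\subset A$ be the annihilator of $Q_x$.

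To exclude the characters outside $Q_x$, we show that $A_0$ acts trivially on $R$. This is an equivariant form of the tangent space bound of \cite[Theorem 1.2]{Bergdall} (compare \cite{BHS2}). It remains possible, a priori, that $A_0$ acts on the forms with different signs along different components through $x$. We rule that out by showing that the sheaf of forms is locally free outside codimension two.

To produce the characters in $Q_x$, it would suffice for $A/A_0$ to act freely on the geometric generic fiber of the weight map. This need not hold at $x$. However, the fixed locus of a self-twist at a \emph{companion point} of $x$ satisfies an explicit linear equation in the weights. We choose a companion point at which none of these equations vanishes identically for $\chi\notin A_0$. All characters in $Q_x$ occur there, and the forms at that point are a quotient of $S_x$. The local model and the companion points are due to Breuil, Hellmann and Schraen \cite{BHS3}.

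\subsection{Organization}
Section \ref{sec:reminder} collects what we need about the eigenvariety of $\U$. Section \ref{sec:twists} analyzes the action of $A$. We pass to $\G$ and prove Theorems \ref{thm:main} and \ref{thm:mult} in Section \ref{sec:application}.

\subsection{Notations and conventions}
We fix an isomorphism of $\bar\Q_p$ with the complex numbers and set $d=[F^+:\Q]$. We enlarge $L$ freely, and constituents of representations are taken over $\bar\Q_p$. The maximal ideal of a local ring $B$ is $\m_B$. The Bruhat order is written $\leq$. The \emph{blocks} of a permutation are the orbits of the group generated by the simple transpositions in a reduced word for it. They are intervals preserved by the permutation, so each inversion lies within one block.

\section{Reminder on unitary eigenvarieties}\label{sec:reminder}

\subsection{Overconvergent forms and companion points}\label{subsec:forms}
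The group $A$ is finite, because the $J_\chi$ are linearly independent. If $\chi\in A$ then $\chi_F$ is unramified wherever $\rho$ is, and it follows that $\chi$ is trivial at the inert places.

By a \emph{level} we mean a compact open subgroup $K=\prod K_v\subset\GL_n(\As)$ such that $\pi_\As^K\neq0$ and $\chi(\det K)=1$ for all $\chi\in A$. We also require $K$ to be small enough that $\U(F^+)$ meets each conjugate of $K\Kin\prod_{v\mid p}\GL_n(\mathcal O_v)$ trivially. The levels form a basis of neighborhoods of the identity.

Let $T$ be the diagonal torus of $\U(F^+\otimes\Q_p)$, let $T_0$ be its maximal compact subgroup, and let $N_0$ be the group of integral upper unipotent matrices. Write $\widehat S(K)$ for the continuous $L$-valued functions on $\U(F^+)\backslash\U(\Af)/K\Kin$, and $\widehat S(K)^{\mathrm{an}}$ for the locally analytic ones. The \emph{Hecke operators} on $(\widehat S(K)^{\mathrm{an}})^{N_0}$ are the spherical operators at the places of $\As$ outside a finite set, and the $U_p$-operators attached to the $t\in T$ with $tN_0t^{-1}\subset N_0$.

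The dual of Emerton's Jacquet module \cite{Emerton} of $\widehat S(K)^{\mathrm{an}}$, localized at $\bar\rho$, defines a coherent sheaf $\mathcal M$ whose support is the eigenvariety $Y_K$. A point $y\in Y_K$ is a pair consisting of a Galois representation and a character $\delta_y$ of $T$. We write $S_y(K)$ for the generalized eigenspace for $y$ in the subspace of $(\widehat S(K)^{\mathrm{an}})^{N_0}$ on which $T_0$ acts by $\delta_y$. It is finite-dimensional. We set $S_x=\bigcup_KS_x(K)$.

By (H1), every automorphic representation contributing to $Y_K$ has cuspidal base change to ${\GL_n}_{/F}$. It is therefore generic at the split places. It is determined by its Galois representation and has multiplicity one \cite[Th\'eor\`emes 5.4 and 5.9]{Labesse}. Together with (H2) this gives $S_x^{\cl}\simeq\pi_\As$.

The character $\delta_x$ is the product of a dominant algebraic character $\lambda$ and an unramified character. For a collection of permutations $u=(u_\sigma)$, let $x_u$ be obtained from $x$ by replacing $\lambda$ with the weight $\lambda_u$ in its orbit under the dot action for which the $i$th character corresponds to the Hodge--Tate weights $h_{\sigma,u_\sigma(i)}$. Thus $x_1=x$. We attach three objects to $x_u$.
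\begin{itemize}
\item $\Lambda_u=L[[t_{\sigma,i}]]$ is the completed local ring of the space of characters of $T_0$ at $\lambda_u$. Up to a uniform sign, $t_{\sigma,i}$ is the $\sigma$-weight of the $i$th universal character minus its value at $\lambda_u$.
\item $M_u$ is the completed stalk of $\mathcal M$ at $x_u$.
\item $R_u\subset\End(M_u)$ is the $\Lambda_u$-algebra generated by the Hecke operators. It carries a conjugate self-dual deformation $\rho_{R_u}$ of $\rho$.
\end{itemize}
We drop the subscript when $u=1$.

\begin{theorem}[Breuil--Hellmann--Schraen]\label{thm:bhs}
Let $K$ be a level and let $u\leq w$.
\begin{enumerate}
\item[(a)] The $\Lambda_u$-module $M_u$ is finite, free and non-zero, and $M_u/\m_{\Lambda_u}M_u$ is dual to $S_{x_u}(K)$. The traces of $\rho_{R_u}$ generate $R_u$ topologically.
\item[(b)] The inclusion of the Verma module of weight $\lambda_u$ in the Verma module of weight $\lambda$ induces a surjection $S_x(K)\to S_{x_u}(K)$.
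\item[(c)] Let $R_u\to B$ be a map to a local Artin $L$-algebra with residue field $L$. The $\sigma$-component of $D_{\mathrm{pdR}}(\rho_B|_{G_{F_{\tilde v}}})$ is a free $B$-module lifting $D_\sigma$. Fontaine's operator $\nu_\sigma$ on it preserves the Hodge flag and a flag lifting $P_{\sigma,\bullet}$. It acts by $t_{\sigma,i}$ on the $i$th graded piece of the latter, and by $t_{\sigma,i}$ on the graded piece of the Hodge flag in degree $h_{\sigma,u_\sigma(i)}$. Both flags are preserved by all automorphisms of $\rho_B|_{G_{F_{\tilde v}}}$.
\item[(d)] There is a complete local $\Lambda$-algebra $R_\infty$ which is a Cohen--Macaulay domain, a maximal Cohen--Macaulay $R_\infty$-module $M_\infty$, and elements $y_1,\dots,y_q\in R_\infty$, such that
\[
\dim R_\infty=q+nd,\qquad M=M_\infty/(y_1,\dots,y_q)M_\infty,
\]
and the image of $R_\infty$ in $\End(M)$ is $R$. Up to adjoining formal variables on both sides, $R_\infty$ is a completed local ring of a normal irreducible component of $\tilde{\mathfrak g}\times_{\mathfrak g}\tilde{\mathfrak g}$. Here $\tilde{\mathfrak g}\to\mathfrak g=\prod_\sigma\mathfrak{gl}_n$ is the Grothendieck--Springer map, and the $t_{\sigma,i}$ correspond to the eigenvalues on the first flag.
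\end{enumerate}
\end{theorem}

\begin{proof}
We give references. The point $x_u$ lies on $Y_K$ by \cite[Theorem 1.3]{BHS3}. The labeling there differs from ours by the longest element, which reverses the Bruhat order. Freeness over $\Lambda_u$ is part of the construction of the eigenvariety.

Part (c) describes the map to the local model constructed in \cite[Section 3]{BHS3}. The flag lifting $P_{\sigma,\bullet}$ comes from a triangulation of $D_{\mathrm{rig}}(\rho_B|_{G_{F_{\tilde v}}})[1/t]$. By (H2) this is the unique triangulation lifting the one defined by the refinement. Uniqueness gives the last sentence of (c). It also shows that $\rho_B$ determines the character of $T$, which with \cite{Carayol} gives the last sentence of (a).

Part (b) follows from the exactness in $V\in\mathcal O_{\mathrm{alg}}$ of the finite slope generalized eigenspaces of $\Hom_{U(\mathfrak g)}(V,\widehat S(K)^{\mathrm{an}})^{N_0}$. See \cite[Lemma 5.2.5]{BHS3} or \cite[Theorem 3.14]{HHS}.

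In (d), $R_\infty$ is the completed local ring of the patched eigenvariety of \cite[Sections 3 and 4]{BHS1}. Its sheaf is Cohen--Macaulay by \cite[Lemma 3.8]{BHS2}. The local deformation spaces away from $p$ are smooth at $\rho$ by \cite[Lemma 1.3.2]{BLGGT}. The factors at $p$ are described by \cite[Theorems 1.4--1.6]{BHS3}.
\end{proof}

We will also use Allen's theorem \cite[Theorem A]{Allen}. Under our hypotheses it says that
\begin{equation}\label{eq:allen}
H^1_g(F^+,\ad\rho)=0.
\end{equation}
In other words, a finitely ramified conjugate self-dual deformation of $\rho$ to $L[\varepsilon]$ which is de Rham above $p$ is trivial.

\subsection{The rank of the sheaf}
The module $M$ need not be free over $R$ \cite{HHS}. The next statement is our substitute for freeness.

\begin{proposition}\label{prop:rank}
The ring $R$ is Cohen--Macaulay of dimension $nd$. There is an integer $r\leq\dim\pi_\As^K$ such that $M_{\mathfrak q}$ is free of rank $r$ over $R_{\mathfrak q}$ for every prime $\mathfrak q\subset R$ of height at most one.
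\end{proposition}

\begin{proof}
The component in Theorem \ref{thm:bhs}(d) is smooth at each point where at most one difference $t_{\sigma,i}-t_{\sigma,j}$, $i<j$, vanishes. Indeed, near such a point $\tilde{\mathfrak g}\times_{\mathfrak g}\tilde{\mathfrak g}$ is smoothly equivalent to the same variety for the centralizer of the semisimple part. That centralizer has semisimple rank at most one. For $\mathfrak{gl}_2$ the two components are vector bundles over $\mathbf P^1$ and $\mathbf P^1\times\mathbf P^1$. Since our component is normal, it is smooth at the point.

Let $R'=R_\infty/(y_1,\dots,y_q)$ and let $r$ be the generic rank of $M_\infty$. Since $M$ is finite over $\Lambda$, the $y_k$ and the $t_{\sigma,i}$ form a system of parameters of $R_\infty$. So $R'$ is finite and free over $\Lambda$. A prime $\mathfrak q\subset R'$ of height at most one lies over a prime of $\Lambda$ of height at most one, and that prime contains at most one of the differences above. Hence $R_\infty$ is regular at the preimage of $\mathfrak q$, and $M_\infty$ is free there by the Auslander--Buchsbaum formula. Thus $M_{\mathfrak q}$ is free of rank $r$ over $R'_{\mathfrak q}$. As $R'$ has no embedded primes, it acts faithfully on $M$. So $R'=R$.

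It remains to bound $r$. By semicontinuity every fiber of $M$ over $\Spec R$ has dimension at least $r$. The same then holds for $\mathcal M$ on a neighborhood of $x$ in $Y_K$. In any such neighborhood we can find a point $y$ of algebraic weight so regular that its slope is non-critical and its crystalline eigenvalues at each $p$-adic place have distinct valuations. The eigenspace at $y$ is classical \cite[Theorem 4.4.5]{Emerton}. By multiplicity one its dimension is $\dim\pi_{y,\As}^K$, where $\pi_y$ is the automorphic representation attached to $y$. So $r\leq\dim\pi_{y,\As}^K$.

Let $v$ be one of the finitely many places of $\As$ at which $K_v$ is not maximal. Both $\pi_v$ and $\pi_{y,v}$ are generic, so they define smooth points of the local framed deformation space \cite[Lemma 1.3.2]{BLGGT}. For $y$ close to $x$ these points lie on the same irreducible component. By \cite[Lemma 1.3.4]{BLGGT}, the two Weil--Deligne representations have isomorphic restrictions to inertia, monodromy operators included. Therefore $\pi_v$ and $\pi_{y,v}$ are full parabolic inductions of unramified twists of one discrete series representation. They are isomorphic as representations of $K_v$, and so $\dim\pi_{y,\As}^K=\dim\pi_\As^K$.
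\end{proof}

\begin{corollary}\label{cor:CH}
An $R$-linear endomorphism of $M$ has at most $\dim\pi_\As^K$ distinct eigenvalues on $M/\m_RM$.
\end{corollary}

\begin{proof}
Let $\Omega\subset\Spec R$ be the open set on which $M$ is locally free of rank $r$. Its complement has codimension at least two and $R$ is Cohen--Macaulay, so $\Gamma(\Omega,\mathcal O)=R$. The characteristic polynomial over $\Omega$ of an endomorphism $f$ is therefore a monic polynomial $P\in R[X]$ of degree $r$. The endomorphism $P(f)$ vanishes at the minimal primes of $R$. Since $M$ is free over $\Lambda$, we get $P(f)=0$. Now reduce modulo $\m_R$.
\end{proof}

\section{The action of the self-twists}\label{sec:twists}

\subsection{Twisting}

\begin{lemma}\label{lem:two}
Every $\chi\in A$ satisfies $\chi^2=1$.
\end{lemma}

\begin{proof}
The representation $V=\ad\rho$ of $G_{F^+}$ is semisimple and self-dual, and neither $V$ nor $V(1)$ has invariants. In the Greenberg--Wiles formula for $V$, the $p$-adic places contribute $dn(n-1)/2$. The real places contribute the opposite amount, by \cite{BC}. So \eqref{eq:allen} implies $H^1_f(F^+,V(1))=0$.

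The conjugate of $\chi_F$ is $\chi_F^{-1}$. If $\chi_F^2\neq1$, then $J_\chi$ generates a summand $\Ind_{G_F}^{G_{F^+}}\chi_F$ of $V$. But $H^1_f(F,\chi_F(1))$ has dimension $d$, by Kummer theory and Dirichlet's unit theorem. Thus $\chi_F^2=1$. The map $\chi\mapsto\chi_F$ is injective by Hilbert's Theorem 90.
\end{proof}

From now on we scale $J_\chi$ so that $J_\chi^2=1$. Then $\epsilon_{\sigma,i}(\chi)=\pm1$. The annihilator of $Q_x$ is
\[
A_0=\{\chi\in A\;:\; i\mapsto\epsilon_{\sigma,i}(\chi)\text{ is constant on each block of }w_\sigma,\text{ for all }\sigma\}.
\]

We let $\chi\in A$ act on $\widehat S(K)$ by multiplication by $\chi\circ\det$. This commutes with $\U(F^+\otimes\Q_p)$ and preserves the eigenvalues of each $x_u$. So $A$ acts on $S_{x_u}(K)$, compatibly with the surjection in Theorem \ref{thm:bhs}(b). It also acts $\Lambda_u$-linearly on $M_u$ and on $R_u$, with
\begin{equation}\label{eq:twist}
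\chi(\tr\rho_{R_u}(g))=\chi_F(g)\tr\rho_{R_u}(g)\qquad(g\in G_F).
\end{equation}

\subsection{The tangent space}

\begin{proposition}\label{prop:tangent}
Let $c(w_\sigma)$ be the number of orbits of $w_\sigma$. The tangent space of $R$ embeds $A$-equivariantly in the direct sum of the characters $\alpha_a$, $a\in I$, and of $\sum_\sigma c(w_\sigma)$ copies of the trivial character.
\end{proposition}

\begin{proof}
Let $\xi:R\to L[\varepsilon]$ be a tangent vector, and write $\xi(t_{\sigma,i})=\varepsilon\,\dot t_{\sigma,i}$. Since $\rho$ is de Rham above $p$, the operator in Theorem \ref{thm:bhs}(c) has the form $\varepsilon\,\dot\nu_\sigma$ with $\dot\nu_\sigma\in\End(D_\sigma)$. The map $\xi\mapsto(\dot\nu_\sigma)_\sigma$ is linear. If all the $\dot\nu_\sigma$ vanish, the deformation $\rho_\xi$ is de Rham above $p$. It is then trivial by \eqref{eq:allen}, and $\xi=0$ by Theorem \ref{thm:bhs}(a). So the map is injective.

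By \eqref{eq:twist}, $\chi$ carries $\rho_\xi$ to the lift $J_\chi(\rho_\xi\otimes\chi_F)J_\chi^{-1}$ of $\rho$. Above $p$ this is conjugation by $J_\chi$. So $\chi$ carries $\dot\nu_\sigma$ to $J_\chi\dot\nu_\sigma J_\chi^{-1}$.

Fix $\sigma$. The $J_\chi$ are simultaneously diagonalizable on $D_\sigma$ and preserve both flags. Choose common eigenvectors $e_i\in P_{\sigma,i}\cap\Fil^{h_{\sigma,w_\sigma(i)}}$ with $e_i\notin P_{\sigma,i-1}$. This basis splits both flags, and $J_\chi e_i=\epsilon_{\sigma,i}(\chi)e_i$. As $\dot\nu_\sigma$ preserves both flags, its off-diagonal entry $(i,j)$ vanishes unless $(\sigma,i,j)\in I$. The group $A$ acts on that entry by $\alpha_{\sigma,i,j}$, and it fixes the diagonal. The $i$th diagonal entry is $\dot t_{\sigma,i}$ if we compute with $P_{\sigma,\bullet}$, and $\dot t_{\sigma,w_\sigma(i)}$ if we compute with the Hodge flag. So the diagonal is constant on the orbits of $w_\sigma$.
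\end{proof}

On dimensions, this is the bound of \cite[Theorem 1.2]{Bergdall}.

\begin{corollary}\label{cor:trivial}
The group $A_0$ acts trivially on $R$.
\end{corollary}

\begin{proof}
Each inversion lies within a block, so $\alpha_a\in Q_x$ for all $a\in I$. Thus $A_0$ acts trivially on $\m_R/\m_R^2$. It then acts unipotently on each $R/\m_R^k$, and a unipotent action of a finite group in characteristic zero is trivial.
\end{proof}

\subsection{Fixed loci at companion points}

\begin{lemma}\label{lem:fixed}
Let $u\leq w$ and $\chi\in A$. For each $\sigma$, the linear form
\begin{equation}\label{eq:form}
\sum_{i=1}^n\bigl(\epsilon_{\sigma,i}(\chi)-\epsilon_{\sigma,w_\sigma^{-1}u_\sigma(i)}(\chi)\bigr)\,t_{\sigma,i}
\end{equation}
lies in the ideal $\mathfrak a_\chi\subset R_u$ generated by the elements $\chi(z)-z$, $z\in R_u$.
\end{lemma}

\begin{proof}
Let $B=R_u/(\mathfrak a_\chi+\m_{R_u}^k)$. By \eqref{eq:twist}, $\rho_B$ and $\rho_B\otimes\chi_F$ have the same trace. So they are conjugate by a matrix $J\in\GL_n(B)$ \cite{Carayol}. Its square is scalar, and after scaling we may assume that $J$ lifts $J_\chi$ and that $J^2=1$.

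Since $\chi_F$ is trivial above $p$, the matrix $J$ is an automorphism of $\rho_B|_{G_{F_{\tilde v}}}$. It preserves both flags of Theorem \ref{thm:bhs}(c). On each graded piece it acts by a square root of $1$ in $B$, hence by the same sign as $J_\chi$. That sign is $\epsilon_{\sigma,i}(\chi)$ on the $i$th piece of the flag lifting $P_{\sigma,\bullet}$. It is $\epsilon_{\sigma,w_\sigma^{-1}(j)}(\chi)$ on the piece of the Hodge flag in degree $h_{\sigma,j}$. Computing one trace with each flag in turn gives
\[
\sum_i\epsilon_{\sigma,i}(\chi)\,t_{\sigma,i}=\tr(J\nu_\sigma)=\sum_i\epsilon_{\sigma,w_\sigma^{-1}u_\sigma(i)}(\chi)\,t_{\sigma,i}
\]
in $B$. This holds for all $k$, and $\mathfrak a_\chi$ is closed.
\end{proof}

We now choose $u$ so that these equations are as restrictive as possible.

\begin{lemma}\label{lem:coxeter}
For each permutation $z\in S_n$ there is a permutation $u\leq z$ such that the orbits of $z^{-1}u$ are the blocks of $z$.
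\end{lemma}

\begin{proof}
Take a reduced word $z=s_{i_1}\cdots s_{i_\ell}$. Let $k_1<\dots<k_m$ be the positions at which a simple transposition occurs for the first time. Deleting those letters gives a permutation $u\leq z$. Deleting them one at a time from right to left shows that $u=r_1\cdots r_mz$, where $r_j$ is the reflection in the root
\[
\beta_j=s_{i_1}\cdots s_{i_{k_j-1}}(\gamma_j),
\]
and $\gamma_j$ is the simple root attached to $s_{i_{k_j}}$.

The difference $\beta_j-\gamma_j$ lies in the span of $\gamma_1,\dots,\gamma_{j-1}$. So the $\beta_j$ are a basis of the span of the $\gamma_j$. Viewed as edges on $\{1,\dots,n\}$, the transpositions $r_j$ therefore form a forest whose components are the blocks of $z$. The product of the edges of a tree, in any order, is a single cycle on its vertices. Hence the orbits of $uz^{-1}$ are the blocks. The same holds for its conjugate $z^{-1}u$, since $z$ preserves each block.
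\end{proof}

\begin{proposition}\label{prop:free}
There is a $u\leq w$ with the following property. If $\chi\in A$ is not in $A_0$, and $f$ is an $R_u$-linear endomorphism of $M_u$, then $f\chi$ has trace zero over $\Lambda_u$.
\end{proposition}

\begin{proof}
Choose each $u_\sigma\leq w_\sigma$ by Lemma \ref{lem:coxeter}. If $\chi\notin A_0$, then for some $\sigma$ the function $i\mapsto\epsilon_{\sigma,i}(\chi)$ is not invariant under $w_\sigma^{-1}u_\sigma$. So \eqref{eq:form} is a non-zero element of $\Lambda_u$.

Let $k$ be an algebraic closure of the fraction field of $\Lambda_u$. The space $M_u\otimes_{\Lambda_u}k$ is a direct sum of generalized eigenspaces, indexed by the $\Lambda_u$-algebra maps $R_u\to k$. The operator $f\chi$ maps the summand for a given map to the summand for its translate by $\chi$. A map fixed by $\chi$ would kill $\mathfrak a_\chi$. By Lemma \ref{lem:fixed} it would kill a non-zero element of $\Lambda_u$, which is absurd. So no summand is fixed, and the trace is zero.
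\end{proof}

\subsection{Constituents}
The actions of $g\in\GL_n(\As)$ and $\chi\in A$ on $S_x$ satisfy $g\chi=\chi(\det g)\chi g$. They define a smooth representation of a central extension $\mathcal G$ of $\GL_n(\As)\times A$ by $\{\pm1\}$. For $\eta\in\widehat A$, let $\pi(\eta)$ be the representation $S_x^{\cl}$ of $\mathcal G$ with the action of $A$ multiplied by $\eta$. These representations are irreducible, and pairwise non-isomorphic by Schur's lemma.

\begin{theorem}\label{thm:constituents}
The representation $S_x$ of $\mathcal G$ has finite length. Its irreducible constituents are exactly the $\pi(\eta)$ with $\eta\in Q_x$.
\end{theorem}

\begin{proof}
Fix a level $K$, and let $\HH_K$ be the Hecke algebra of $\GL_n(\As)$ relative to $K$. The crossed product $\HH_K\rtimes A$ acts on $S_x(K)$, and dually on $M$. The $\HH_K$-module $\pi(1)^K=\pi_\As^K$ is absolutely simple.

We first bound the constituents. The algebra $\HH_K\rtimes A_0$ acts $R$-linearly on $M$, by Corollary \ref{cor:trivial}. Filtering $M/\m_\Lambda M$ by powers of $\m_R$ shows that each constituent of $S_x(K)$ for this algebra is dual to a constituent of $M/\m_RM$. One of them is $\pi(1)^K$. Suppose that another, $V$, is not isomorphic to it. By the density theorem, some element of $\HH_K\rtimes A_0$ has $\dim V+\dim\pi_\As^K$ distinct eigenvalues on $V\oplus\pi(1)^K$. This contradicts Corollary \ref{cor:CH}.

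Now let $V$ be a simple $\HH_K\rtimes A$-subquotient of $S_x(K)$. We have just seen that $\Hom_{\HH_K\rtimes A_0}(\pi(1)^K,V)$ is non-zero. The abelian group $A/A_0$ acts on this space. An eigenvector gives an isomorphism $\pi(\eta)^K\simeq V$ with $\eta\in Q_x$.

Next we show that every $\eta\in Q_x$ occurs. Take $u$ as in Proposition \ref{prop:free}. By Theorem \ref{thm:bhs}(a,b), $S_{x_u}(K)$ is a non-zero $\HH_K\rtimes A$-equivariant quotient of $S_x(K)$. So its constituents are the $\pi(\eta)^K$, $\eta\in Q_x$, with multiplicities $m_\eta$ which are not all zero. Let $\chi\in A$ lie outside $A_0$. Since $\HH_K$ surjects onto $\End(\pi(1)^K)$, we can choose $f\in\HH_K$ such that $f\chi$ has trace $1$ on $\pi(1)^K$. Reducing Proposition \ref{prop:free} modulo $\m_{\Lambda_u}$ gives
\[
\sum_{\eta\in Q_x}m_\eta\,\eta(\chi)=\tr\bigl(f\chi\mid S_{x_u}(K)\bigr)=0.
\]
This holds for every non-trivial element of $A/A_0=\widehat{Q_x}$. By Fourier inversion the $m_\eta$ are all equal, and so they are all positive.

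Finally let $K$ vary. An irreducible subquotient of $S_x$ has non-zero invariants under some level $K$, and it is determined by the resulting simple $\HH_K\rtimes A$-module. So the irreducible subquotients are as claimed. They all have non-zero invariants under any one fixed level $K$, and $S_x(K)$ is finite-dimensional. Hence $S_x$ has finite length.
\end{proof}

\section{Application to special unitary groups}\label{sec:application}

\subsection{Restriction of forms}
The following comparison is the analog for $\G$ of the one used for $\SL_2$ in \cite{JL}.

\begin{lemma}\label{lem:restrict}
Restriction to $\G(\Af)$ gives an isomorphism $(S_x)^A\to S_x^{\G}$. It is equivariant for $\SL_n(\As)$ and for the $U_p$-operators of $\G$.
\end{lemma}

\begin{proof}
Equivariance is clear. The functions $f$ and $\chi f$ have the same restriction, so averaging over $A$ proves surjectivity.

Suppose that $f\in S_x(K)^A$ vanishes on $\G(\Af)$. Then it vanishes on $\U(F^+)\G(\Af)K\Kin T_0$. Since $\det:\U(F^+)\to\C(F^+)$ is onto, this set is the kernel of the map from $\U(\Af)$ to the finite group
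\[
\Delta_K=\C(F^+)\backslash\C(\Af)/\det(K\Kin T_0).
\]
So $\sum_{\chi\in\widehat{\Delta}_K}\chi f=0$. The function $\chi f$ is a generalized eigenvector for the twist of $x$ by $\chi$, and that twist equals $x$ only if $\chi\in A$. The component of the sum at $x$ is therefore $|A|f$, and $f=0$.
\end{proof}

\begin{remark}\label{rem:summand}
For $K$ small we have $\C(F^+)\cap\det(K\Kin T_0)=1$. A finite slope form on $\G$ of weight $\lambda$ and level $K\Kin\cap\G(\Af)$ then extends uniquely to $\U(F^+)\G(\Af)K\Kin T_0$, and by zero to a finite slope form on $\U$. The proof above shows that the space of these forms on $\G$ is a direct sum indexed by twist classes of eigensystems on $\U$. Distinct twist classes can have the same eigenvalues on $\G$, already for $n=2$ \cite{JL}. Our theorems describe one summand at a time.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Taking $A$-invariants is exact, and $\pi(\eta)^A$ is the sum of the $\tau\in\Pi$ with $\eta_\tau=\eta$. So (a) is equivalent to (c) by Lemma \ref{lem:restrict} and Theorem \ref{thm:constituents}.

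If $\pi_v$ is unramified, its $\SL_n(\mathcal O_v)$-invariants are its $\GL_n(\mathcal O_v)$-invariants. By Theorem \ref{thm:constituents} the same is true of $S_x$ for $v\notin S$. Let $V\subset S_x^{\G}$ be the subspace fixed by all these groups. It has finite length under $\prod_{v\in S}\SL_n(F_v^+)$, and (a) holds if and only if $\tau_S$ is a constituent of $V$.

Let $\n$ be the ideal of Hecke operators of $\G$, outside $S$ and at $p$, which vanish at $x$. A power of $\n$ kills $V$, and $E_S=V[\n]$. Each quotient $V[\n^{k+1}]/V[\n^k]$ embeds in a finite sum of copies of $V[\n]$. So $V$ and $E_S$ have the same constituents, and (a) is equivalent to (b).
\end{proof}

\subsection{Hecke algebras and multiplicities}
Fix a level $K$ which is maximal outside $S$. Recall that $R_\G\subset R$ is the $\Lambda$-subalgebra generated by the Hecke operators of $\G$. It is contained in $R^A$. Like every $\Lambda$-subalgebra of $R$, it is closed, complete and local with residue field $L$. By Hensel's lemma, such a subalgebra contains every unit of $R$ of which it contains a positive power.

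\begin{proposition}\label{prop:invariants}
Suppose that each irreducible constituent of $\rho|_{G_E}$ is absolutely irreducible on every open subgroup. Then $R_\G=R^A$.
\end{proposition}

\begin{proof}
We first show that $R_\G$ contains $\tr\rho_R(G_E)$. Let $T_{v,1}$ and $T_{v,n}$ be the usual operators at a split place $v\notin S$, for either choice of $\tilde v$. The operator $T_{v,n}$ is translation by a central element. By the finiteness of class groups of $\C$, a power of it acts through $T_0$. So $T_{v,n}\in\Lambda$. The operator $T_{v,1}^nT_{v,n}^{-1}$ is a Hecke operator of $\G$. Therefore $(\tr\rho_R(g))^n\in R_\G$ for Frobenius elements $g$ at split places, and so for all $g\in G_F$ by the Chebotarev density theorem. It follows that $\tr\rho_R(g)\in R_\G$ whenever $\tr\rho(g)\neq0$.

The constituents $\rho_1,\dots,\rho_m$ of $\rho|_{G_E}$ have disjoint Hodge--Tate weights. So they remain irreducible and pairwise non-isomorphic on every open subgroup. The image of each open coset in $G_E$ therefore spans $\prod_j\End(\rho_j)$, and $\tr\rho$ does not vanish identically on it. Thus $\tr\rho$ is non-zero on a dense subset of $G_E$, and $\tr\rho_R(G_E)\subset R_\G$.

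For $\gamma\in\Gal(E/F)$, let $\mathcal A_\gamma\subset M_n(R)$ be the $R_\G$-span of the $\rho_R(g)$ with $g\mapsto\gamma$. The finite $R_\G$-algebra $\mathcal A_1$ surjects onto $\prod_j\End(\rho_j)$, with kernel its Jacobson radical. Lift a rank one idempotent to an idempotent $e\in\mathcal A_1$. Since $G_F$ permutes the $\rho_j$ transitively, the ideal $\sum_\gamma\mathcal A_\gamma e\mathcal A_{\gamma^{-1}}$ of $\mathcal A_1$ surjects onto $\prod_j\End(\rho_j)$. So we may write
\[
1=\sum_ka_keb_k,\qquad a_k\in\mathcal A_{\gamma_k},\quad b_k\in\mathcal A_{\gamma_k^{-1}}.
\]
Set $R_\gamma=\tr(e\mathcal A_\gamma e)$. The trace is a ring isomorphism $eM_n(R)e\to R$, so $R_\gamma R_{\gamma'}\subset R_{\gamma\gamma'}$. For $z\in\mathcal A_\gamma$ we have $\tr z=\sum_k\tr(eb_kza_ke)\in R_\gamma$. Thus $\sum_\gamma R_\gamma$ is a $\Lambda$-subalgebra containing all traces, and it equals $R$ by Theorem \ref{thm:bhs}(a). By \eqref{eq:twist}, $\chi$ acts on $R_\gamma$ by $\chi_F(\gamma)$. We conclude that $R^A=\tr(e\mathcal A_1e)\subset R_\G$.
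\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
A product of $\ell$ distinct simple transpositions has $\ell$ inversions and $n-\ell$ orbits. So the representation in Proposition \ref{prop:tangent} has dimension $nd=\dim R$. Hence $R$ is regular, and that representation is its tangent space. Lift a basis of eigenvectors of $\m_R/\m_R^2$ to eigenvectors in $\m_R$. Together with Proposition \ref{prop:invariants}, this proves (a).

The module $M$ is maximal Cohen--Macaulay over the regular ring $R$, so it is free. Its rank is at most $\dim\pi_\As^K$ by Proposition \ref{prop:rank}. The dual of $M/\m_RM$ contains $\pi(1)^K$, and so equals it.

Let $\n$ be the maximal ideal of $R^A$. The space $S_x(K)[\n]$ is dual to $M/\n M$. The graded module of $M/\n M$ for the $\m_R$-adic filtration is
\[
\operatorname{gr}(R/\n R)\otimes_L M/\m_RM,
\]
equivariantly for $\HH_K\rtimes A$. So the multiplicity of $\pi(\eta)^K$ in $S_x(K)[\n]$ is the dimension of the $\eta$-eigenspace of $R/\n R$.

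By (a), $R/\n R$ has a basis consisting of the monomials with no non-constant invariant divisor. Since $A$ has exponent two, these are the squarefree monomials in variables indexed by $I$ whose characters are linearly independent. The resulting count does not depend on $K$. Finally, $E_S$ is the union of the spaces $S_x(K)[\n]^A$ as $K$ shrinks at the places of $S$, by Lemma \ref{lem:restrict} and Proposition \ref{prop:invariants}. This proves (b).
\end{proof}

We end with an example and two remarks.

\begin{example}\label{ex:cm}
Let $n=2^k$. Let $E^+/F^+$ be a totally real multiquadratic extension of degree $n$, unramified at the places inert in $F$, and set $E=E^+F$. Let $\psi$ be a conjugate self-dual Hecke character of $E$, unramified above the inert places, whose automorphic induction to $F$ is regular algebraic. This induction descends to a representation $\pi$ of $\U$ \cite{Labesse}. Hypotheses (H1) and (H2) hold for all large primes $p$ which split completely in $E$.

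Here $\widehat A=\Gal(E/F)$. The Frobenius eigenlines at $\tilde v$ are indexed by the places of $E$ above $\tilde v$, and $\alpha_{\sigma,i,j}$ is the element of $\Gal(E/F)$ exchanging the $i$th and $j$th places. The local representations above $p$ are sums of characters, so every critical type occurs.

Take $w_\sigma$ to be the transposition $(1\;n)$ for one $\sigma$, and the identity for the others. Then $Q_x=\widehat A$, so every member of $\Pi$ occurs in $S_x^{\G}$. Only one of the $n$ values of $\eta_\tau$ occurs classically. Lemma \ref{lem:fixed} applied at $x$ itself detects just the subgroup of order two generated by $\alpha_{\sigma,1,n}$. For $n\geq4$ this is why the companion point is needed.
\end{example}

\begin{remark}\label{rem:cubic}
Proposition \ref{prop:invariants} fails without its hypothesis. Take $n=3$, and induce a character as in Example \ref{ex:cm} from a cyclic cubic extension. Then $A=1$. Let $w_\sigma=(1\;2)$ for one $\sigma$, and the identity otherwise. By Proposition \ref{prop:tangent}, $R$ is regular and has a tangent vector $\xi\neq0$ for which all the $\dot\nu_\sigma$ have zero diagonal. By \eqref{eq:allen}, its class lies in the off-diagonal summand of $\ad\rho$. In particular the character of $T$ is constant along $\xi$.

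Let $J$ intertwine $\rho$ with its twist by a cubic character of the extension. The derivative along a class in $H^1(G_F,\ad\rho)$ of a class function on $\PGL_3$ is linear in the class and invariant under $\Ad J$. As $1+\Ad J+\Ad J^2$ kills the off-diagonal summand, the spherical operators of $\G$ are constant along $\xi$ too. So $R_\G\neq R$, and $E_S$ contains non-classical eigenforms although $A$ is trivial.
\end{remark}

\begin{remark}
For general critical types, Theorem \ref{thm:main} decides which multiplicities are positive, but we have not computed them. A formula would have to include the contribution of the singularities of the local model. For $\U$ with $n=3$, that contribution is determined in \cite{HHS}.
\end{remark}

\end{document}
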